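\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\wt}{\widetilde}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\hull}{\operatorname{hull}}

\title{Action rigidity and its failure for free products of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group is \emph{action rigid} if every group with which it shares a model geometry is abstractly commensurable to it. We give a necessary and sufficient condition on one-ended, virtually torsion-free hyperbolic groups $H_1,\ldots,H_k$ for all of the groups $H_1*\cdots*H_k*F_n$, $n\geq1$, to be action rigid: each $H_i$ must be rigid with respect to actions on graphs. This removes the discreteness assumptions from theorems of Stark--Woodhouse and Margolis--Shepherd--Stark--Woodhouse. The main step is to show that any two geometric actions of a one-ended hyperbolic group on the same graph have the same covolume. We also show that the condition can fail, by constructing a hyperbolic CAT(0) cube complex with infinitely many pairwise incommensurable, one-ended, virtually special uniform lattices. This answers two questions of Stark--Woodhouse in the negative and disproves Haglund's conjecture that Leighton's theorem extends to special cube complexes.
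\end{abstract}

\maketitle

\section{Introduction}

Two groups have a \emph{common model geometry} if they act geometrically, that is, properly and cocompactly by isometries, on one proper geodesic metric space. Such groups are quasi-isometric, and it is natural to ask when they must be \emph{commensurable}, by which we always mean that they have isomorphic finite-index subgroups. The answer may depend on which groups are allowed. Throughout the paper, $\cC$ denotes one of three classes: all groups, residually finite groups, or virtually torsion-free groups. A group $G$ is \emph{action rigid in $\cC$} if every group in $\cC$ that has a common model geometry with $G$ is commensurable to $G$.

Stark--Woodhouse \cite[Theorem 1.1]{SW} proved that an infinite-ended free product $H_1*\cdots*H_k*F_n$ of uniform rank-1 lattices and a free group is action rigid in the class of residually finite groups. Margolis--Shepherd--Stark--Woodhouse \cite{MSSW} isolated the relevant property of the factors. They call a group \emph{graphically discrete} if $\Aut(X)$ is compact-by-discrete for every graph $X$ on which the group acts geometrically. They prove \cite[Theorem C]{MSSW} that a finitely presented, infinite-ended, virtually torsion-free group with graphically discrete one-ended factors is action rigid among virtually torsion-free groups. In both papers, discreteness supplies the common covers of vertex spaces that are then glued together by a version of Leighton's theorem. Stark--Woodhouse asked whether every free product of two one-ended residually finite hyperbolic groups is action rigid \cite[Question 1.8]{SW}.

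We find the exact hypothesis that is needed on the factors, and we show that it is not automatic.

\begin{defi}
A finitely generated group $A$ is \emph{graph rigid in $\cC$} if, whenever $A$ and a group $B\in\cC$ act geometrically on the same connected locally finite graph, $A$ and $B$ have isomorphic finite-index subgroups. It is \emph{strongly graph rigid in $\cC$} if these subgroups can always be chosen to have equal covolume on the graph.
\end{defi}

\begin{thm}\label{thm:main}
Let $H_1,\ldots,H_k\in\cC$ be one-ended, virtually torsion-free hyperbolic groups. The following are equivalent.
\begin{enumerate}
\item Each $H_i$ is graph rigid in $\cC$.
\item Every infinite-ended hyperbolic group, each of whose one-ended factors is isomorphic to some $H_i$, is action rigid in $\cC$.
\item The group $H_1*\cdots*H_k*F_n$ is action rigid in $\cC$ for infinitely many $n$.
\end{enumerate}
\end{thm}

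\begin{coro}\label{cor:closed}
A free product of finitely many one-ended, virtually torsion-free hyperbolic groups that are action rigid among all groups is again action rigid among all groups.
\end{coro}

For example, uniform lattices in Bourdon's buildings with chambers having at least six sides are quasi-isometrically rigid \cite{BP,Haglund,Agol}, so their free products are action rigid. These lattices are not graphically discrete \cite{MSSW}, and the earlier theorems do not apply to them. The analogue of Corollary~\ref{cor:closed} for quasi-isometric rigidity is false \cite{Whyte,LS}.

There is also an exact criterion without hyperbolicity. A group is \emph{finite index rigid} if isomorphic finite-index subgroups of it have the same index. Call a group \emph{admissible in $\cC$} if it is graph rigid in $\cC$ and, in case it is finite index rigid, strongly so.

\begin{thm}\label{thm:general}
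Let $A$ be one-ended, finitely presented, residually finite and virtually torsion-free. Then $A*F_n$ is action rigid in $\cC$ for all $n\geq1$ if and only if $A$ is admissible in $\cC$. Moreover, a finitely presented infinite-ended group whose one-ended factors are all admissible groups of this kind is action rigid in $\cC$.
\end{thm}

The positive statements are proved together as Theorem~\ref{thm:comb}, which also contains the results of \cite{SW} and \cite{MSSW} quoted above; see Remark~\ref{rem:gd}.

Theorem~\ref{thm:main} leads to a second question of Stark--Woodhouse \cite[Question 1.9]{SW}: must two one-ended residually finite hyperbolic groups acting geometrically on one simplicial complex be commensurable? A related conjecture of Haglund \cite{Haglund} (see \cite{Woodhouse}) predicts that compact special cube complexes with isomorphic universal covers have a common finite cover. Complexes with a common cover but no common finite cover arise from products of trees \cite{BM} and from quasi-trees \cite{BrS}, but those examples settle neither problem.

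\begin{thm}\label{thm:example}
There are compact non-positively curved cube complexes $X_1,X_2,\ldots$ with isomorphic universal covers such that the groups $\Gamma_m=\pi_1(X_m)$ are one-ended, hyperbolic, and pairwise not commensurable.
\end{thm}

The groups $\Gamma_m$ are torsion-free. By Agol's theorem \cite{Agol}, each $X_m$ has a special finite cover and each $\Gamma_m$ is residually finite.

\begin{coro}\label{cor:example}
\begin{enumerate}
\item There are incommensurable one-ended residually finite hyperbolic groups that act geometrically on the same simplicial complex.
\item For every residually finite hyperbolic group $H'$, the group $\Gamma_1*H'$ shares a model geometry with residually finite hyperbolic groups from infinitely many commensurability classes.
\item There are compact special cube complexes with isomorphic universal covers and no common finite cover.
\end{enumerate}
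\end{coro}

\begin{rema}
One problem raised in \cite{SW} is not settled here. A uniform rank-1 lattice is graphically discrete \cite{MSSW}, so it is graph rigid among all groups exactly when the finite extensions of its finite-index subgroups are residually finite. We do not know whether this always holds. Hence we do not decide whether residual finiteness can be dropped from \cite[Theorem 1.1]{SW} for every choice of lattices.
\end{rema}

\subsection{Covolumes of hyperbolic groups}
We replace Leighton's theorem by a count of the factors in a Kurosh decomposition, in the spirit of \cite{Whyte,BJN,LS}. The count works when commensurations between factors preserve covolume. For hyperbolic factors this is guaranteed by the next result.

\begin{thm}\label{thm:covol}
Any two geometric actions of a one-ended hyperbolic group on the same connected locally finite graph have the same covolume.
\end{thm}

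Applied to isomorphic finite-index subgroups acting on a Cayley graph, this recovers Lazarovich's theorem \cite{Laz} that one-ended hyperbolic groups are finite index rigid. For free actions, \cite[Theorem B]{Laz} bounds the ratio of the two covolumes by a constant depending on the graph. To get equality we use an invariant defined by random simplicial complexes, modelled on Gaboriau's cost \cite{Gab}. Our proof that it is positive adapts Lazarovich's strategy of combining Mineyev's bicombing, tracks, and cohomology.

\subsection{Twisted double covers}
For Theorem~\ref{thm:example}, we map a graph to a cube complex $Y$ and choose a double cover of the graph that becomes trivial over the universal cover of $Y$, but over no finite cover. The Rips construction \cite{Rips} produces this from a finite extension that is not residually finite. We then attach surfaces so that the double cover can be read off from the coarse geometry of the fundamental group. The link between separability and commensurability goes back to \cite{Haglund}, and the twisting is reminiscent of the graphs of Cai--F\"urer--Immerman \cite{CFI}. Finite extensions that are not residually finite also obstruct rigidity in \cite[Section 7]{SW}, where they are subgroups. Here the extension appears as a quotient of a subgroup, so the groups themselves can be residually finite.

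\section{Preliminaries}

A graph carrying a geometric action is always connected, simplicial and locally finite, and the action is by automorphisms. We write $A^{*p}$ for the free product of $p$ copies of $A$. Balls $B(x,R)$ and neighborhoods $N_r(\cdot)$ are closed, and $(a|b)_x$ is the Gromov product.

\subsection{Covolume}
If $A$ acts on a set $\Omega$ with finite stabilizers and finitely many orbits, put
\[\covol(A,\Omega)=\sum_{x\in A\backslash\Omega}\frac1{|A_x|}.\]
For a graph $X$ put $\covol(A,X)=\covol(A,VX)$. Covolume is multiplied by $d$ if $A$ is replaced by a subgroup of index $d$, or if $\Omega$ is replaced by an $A$-set with an equivariant $d$-to-one map onto $\Omega$.

\begin{lemma}\label{lem:ratio}
Let $G$ and $G'$ map with finite kernels onto uniform lattices in a locally compact group $L$. The ratio $\covol(G',\Omega)/\covol(G,\Omega)$ is the same for all non-empty $L$-sets $\Omega$ with finitely many orbits and compact open stabilizers.
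\end{lemma}

\begin{proof}
It suffices to compare transitive sets $L/K$ and $L/K'$. The set $L/(K\cap K')$ maps onto each of them with finite fibers of constant size.
\end{proof}

\begin{lemma}\label{lem:free}
Let $A$ act geometrically on a graph $X$, and let $t$ be a multiple of the orders of all vertex stabilizers. The action on $VX$ lifts to a free action on $VX\times\{1,\ldots,t\}$, which has $t\covol(A,X)$ orbits.
\end{lemma}

\begin{proof}
Map $t/|A_x|$ copies of $A$ onto each orbit $Ax$, and identify each fiber with $\{1,\ldots,t\}$.
\end{proof}

\subsection{The Stallings--Dunwoody decomposition}
A finitely presented group splits as a finite graph of groups with finite edge groups and finite or one-ended vertex groups \cite{Dun}. The conjugates of the one-ended vertex groups are the maximal one-ended subgroups, and we call them the \emph{one-ended factors}. The finite set of their commensurability classes is a commensurability invariant. We use the locally compact form of Dunwoody's theorem; see \cite[Theorem 10.3]{MSSW} and \cite{KM}.

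\begin{thm}\label{thm:tree}
Let a finitely presented infinite-ended group act geometrically on a proper geodesic space $X$. Then $\Isom(X)$ acts cocompactly and without inversions on a tree, with compact open edge stabilizers, so that each vertex stabilizer is either compact, or compactly generated and one-ended.
\end{thm}

\begin{lemma}\label{lem:vtf}
A finite graph of virtually torsion-free groups with finite edge groups has virtually torsion-free fundamental group.
\end{lemma}

\begin{proof}
This is standard; see \cite{BJN}. Killing a torsion-free normal subgroup of finite index in each vertex group gives a map to a virtually free group that is injective on finite subgroups. Take the preimage of a free subgroup of finite index.
\end{proof}

\subsection{Coarse cochains}
A \emph{simplex} in a graph $X$ will mean any finite non-empty set of vertices. We use oriented chains and cochains with rational coefficients, and write $\partial^*$ for the coboundary. A cochain is \emph{coarse} if, for every $D$, it is non-zero on only finitely many simplices of diameter at most $D$. Coarse cochains form a complex \cite{Roe}, and a \emph{coarse coboundary} is the coboundary of a coarse cochain. Quasi-isometries induce isomorphisms on the cohomology of this complex, since the prism operator gives a chain homotopy between maps at bounded distance.

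\begin{lemma}\label{lem:cocycle}
Let $X$ be a Cayley graph of a one-ended hyperbolic group $A$. There are $n\geq2$, constants $D,r_0>0$, and a coarse $n$-cocycle $c$ such that:
\begin{enumerate}
\item $c$ is not a coarse coboundary;
\item $c(\sigma)=0$ whenever $(a|b)_1>r_0$ for all distinct $a,b\in\sigma$;
\item every coarse $n$-cocycle that vanishes on all simplices of diameter at most $D$ is a coarse coboundary.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hull(\sigma)$ be the set of vertices on geodesics between points of $\sigma$. These finite sets are uniformly quasi-convex and increase with $\sigma$. For large $D$, the Rips complex $P=P_D(X)$ and its full subcomplexes on the sets $\hull(\sigma)$ are contractible. This is the argument of \cite[III.$\Gamma$.3.23]{BH}: push a vertex farthest from a basepoint in $\hull(\sigma)$ a distance $\lfloor D/2\rfloor$ towards the basepoint, and then to a nearest vertex of $\hull(\sigma)$.

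The complex $C_*(P)$ is a finite resolution of $\Q$ by finitely generated projective $\Q A$-modules, and its dual is the complex $C^*_c(P)$ of finitely supported cochains. If the dual were exact, it would be contractible, and so would $C_*(P)$. Hence $H^n_c(P)\neq0$ for some $n$. Since $P$ is contractible and one-ended, $n\geq2$. Let $c_0$ represent a non-zero class, with support in $B(1,r_0)$.

By the acyclic carrier theorem, the identity of $C_*(P)$ extends to a chain map $s$ from all chains to $C_*(P)$, with $s(\sigma)$ supported in $\hull(\sigma)$. Likewise there is a chain homotopy $h$ with $\mathrm{id}-s=\partial h+h\partial$ and $h(\sigma)$ supported in $\hull(\sigma)$. The cocycle $c=c_0\circ s$ is coarse and restricts to $c_0$ on $P$, which gives (1). A geodesic $[a,b]$ has distance at least $(a|b)_1$ from $1$, which gives (2). A coarse cocycle $c'$ that vanishes on $P$ equals $\partial^*(c'\circ h)$, and $c'\circ h$ is coarse. This gives (3).
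\end{proof}

\section{Covolume rigidity}

In this section we prove Theorem~\ref{thm:covol}. Fix a one-ended hyperbolic group $A$, and let $n$, $r_0$ and $c$ be given by Lemma~\ref{lem:cocycle}.

\subsection{An invariant proportional to covolume}
Let $A$ act geometrically on a graph $X$, freely on vertices. A set $\Sigma$ of $n$-simplices of bounded diameter in $X$ is \emph{detecting} if every coarse $n$-cocycle that vanishes on $\Sigma$ is a coarse coboundary. For each $D$, the sets of $n$-simplices of diameter at most $D$ form a compact space in the product topology. A \emph{random detecting set} is a Borel probability measure on one of these spaces whose closed support consists of detecting sets. Let $\deg_\Sigma(x)$ be the number of simplices of $\Sigma$ containing $x$, and define
\[v(A,X)=\inf\sum_{x\in A\backslash VX}\E\deg_\Sigma(x),\]
where the infimum is over $A$-invariant random detecting sets.

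\begin{lemma}\label{lem:v}
\begin{enumerate}
\item The number $v(A)=v(A,X)$ is finite, and depends on neither $X$ nor the action.
\item For fixed $X$, the ratio $v(A,X)/\covol(A,X)$ does not depend on the action.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given two actions, on $X$ and $X'$, choose an equivariant map $f:VX\to VX'$. It is a quasi-isometry. Let $f\Sigma$ be the set of $n$-simplices that are images of members of $\Sigma$. If $\Sigma$ is detecting and a coarse cocycle $c'$ vanishes on $f\Sigma$, then $f^*c'$ vanishes on $\Sigma$. So $f^*c'$, and hence $c'$, is a coarse coboundary. The continuous map $\Sigma\mapsto f\Sigma$ therefore preserves invariant random detecting sets. Moreover $\deg_{f\Sigma}(y)\leq\sum_{f(x)=y}\deg_\Sigma(x)$, and the preimage of a set of orbit representatives is a set of orbit representatives. Thus $v(A,X')\leq v(A,X)$, and equality follows by symmetry. Finiteness follows from Lemma~\ref{lem:cocycle}(3).

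(2) The two actions give uniform lattices $A_1,A_2$ in $L=\Aut(X)$. Let $\Sigma$ be an $A_1$-invariant random detecting set, and put $u(x)=\E\deg_\Sigma(x)$. Average the law of $g\Sigma$ over the invariant probability measure on the compact space $L/A_1$. The result is an $L$-invariant random detecting set with expected degree
\[u'(x)=\int_{L/A_1}u(g^{-1}x)\,dg.\]
The fibers of the map $gA_1\mapsto A_1g^{-1}x$ are free $L_x$-orbits, so they all have the same measure. Hence $u'(x)$ is the mean of $u$ over $A_1\backslash Lx$, and $u$ and $u'$ have the same mean over $A_1\backslash VX$. By Lemma~\ref{lem:ratio}, each $L$-orbit occupies the same proportion of $A_1\backslash VX$ as of $A_2\backslash VX$. So $u'$ has that same mean over $A_2\backslash VX$. This proves one inequality, and the other is symmetric.
\end{proof}

\subsection{Positivity}
Now let $X$ be a Cayley graph of $A$. Write $(a|b)=(a|b)_1$, and choose $\delta$ so that $(a|b)\geq\min\{(a|u),(u|b)\}-\delta$ for all vertices. If $p$ lies on a geodesic $[a,b]$, then $(p|a)+(p|b)=d(1,p)+(a|b)$, and therefore
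\begin{equation}\label{eq:max}
\max\{(p|a),(p|b)\}\geq d(1,p)-\delta.
\end{equation}

\begin{thm}[{Mineyev \cite[Theorem 10]{Min}}]
There are a constant $\kappa$ and rational $1$-chains $q_{ab}$ in the graph $X$, depending equivariantly on $a,b\in VX$, with the following properties: $\partial q_{ab}=b-a$; $q_{ba}=-q_{ab}$; the support of $q_{ab}$ lies within distance $\kappa$ of every geodesic $[a,b]$; and $\|q_{ab}+q_{bu}+q_{ua}\|_1\leq\kappa$ for all $a,b,u$.
\end{thm}

Set $t=r_0+3\kappa+4\delta+2$ and $R=t+\delta+2\kappa+2$. For a vertex $a$ let
\[U_a=\{u\in VX\mid (u|a)>r_0+2\delta\}.\]
Any two points of $U_a$ have Gromov product greater than $r_0$. If $(a|b)\leq r_0$, then $U_a$ and $U_b$ are disjoint, and $(u|u')\leq r_0+2\delta$ for all $u\in U_a$ and $u'\in U_b$.

\begin{lemma}\label{lem:drift}
Suppose that $a,b\notin B(1,R)$, that $(a|b)\leq r_0$, and that
\[\sum_{e\subset B(1,R)}\bigl|\,|q_{ab}(e)|-|q_{a'b'}(e)|\,\bigr|<1.\]
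Then one of $a',b'$ lies in $U_a$ and the other in $U_b$.
\end{lemma}

\begin{proof}
Choose a vertex $p\in[a,b]$ with $t\leq(p|b)<t+1$. Then $(p|a)\leq r_0+\delta$, so $d(1,p)\leq t+1+\delta$ by \eqref{eq:max}. Thus $B(p,2\kappa+1)\subset B(1,R)$.

For $0\leq j<d(a,b)$, the chain $q_{ab}$ has total flux $1$ across the edges joining the spheres of radius $j$ and $j+1$ about $a$. Choose $j$ so that $p$ lies on one of these spheres. The edges carrying this flux lie within $\kappa$ of $[a,b]$, hence in $B(p,2\kappa+1)$. By hypothesis, $q_{a'b'}$ is non-zero on one of them. So some vertex $p'\in[a',b']$ has $d(p,p')\leq3\kappa+1$, and
\[d(1,p')\geq(p'|b)\geq t-3\kappa-1.\]
By \eqref{eq:max}, some $u\in\{a',b'\}$ has $(u|p')\geq t-3\kappa-1-\delta$. Then $(u|b)\geq t-3\kappa-1-2\delta>r_0+2\delta$, so $u\in U_b$. Symmetrically, one of $a',b'$ lies in $U_a$, which is disjoint from $U_b$.
\end{proof}

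Call a $1$-simplex $ab$ \emph{far from $x$} if $(a|b)_x>R+\kappa$. In that case $q_{ab}$ vanishes on $B(x,R)$. Call a triangle $\tau=\{a,b,u\}$ \emph{bad at $x$} if it has a vertex in $B(x,R)$ or has no side far from $x$. Define
\[m(\tau,x)=\mathbf 1[\tau\text{ is bad at }x]+\sum_{e\subset B(x,R)}|(q_{ab}+q_{bu}+q_{ua})(e)|.\]
The points at which $\tau$ is bad lie within a uniform distance of a vertex or of a center of $\tau$. Together with Mineyev's bound, this gives a constant $M$ such that
\begin{equation}\label{eq:mass}
\sum_{x\in VX}m(\tau,x)\leq M\qquad\text{for every triangle }\tau.
\end{equation}

\begin{prop}\label{prop:lower}
Let $\Sigma$ be detecting, and let $K$ be the simplicial complex consisting of all faces of members of $\Sigma$. Then $\sum_\tau m(\tau,1)\geq1$, where $\tau$ runs over the triangles of $K$.
\end{prop}

\begin{proof}
Suppose the sum is less than $1$. Then no vertex of $K$ lies in $B(1,R)$, and each triangle of $K$ has a side far from $1$. We show that $c$ agrees on $\Sigma$ with the coboundary of a finitely supported cochain.

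Form a graph whose vertices are the edges of $K$ that are not far from $1$, two being adjacent if they are sides of a triangle of $K$. Call a component $C$ of this graph a \emph{track} if it contains an edge $a_Cb_C$ with $(a_C|b_C)\leq r_0$, and fix such an edge in each track. If $ab$ and $a'b'$ are adjacent through a triangle $\tau$, then the third side of $\tau$ is far, so
\[\sum_{e\subset B(1,R)}\bigl|\,|q_{ab}(e)|-|q_{a'b'}(e)|\,\bigr|\leq m(\tau,1).\]
An embedded path in a track uses each triangle at most once. Lemma~\ref{lem:drift} therefore shows that every edge in a track $C$ joins $U_{a_C}$ to $U_{b_C}$. In particular its Gromov product is at most $r_0+2\delta$.

Call a simplex of $K$ \emph{marked} if it has an edge in a track. Simplices of $K$ have bounded diameter, so only finitely many are marked. If a triangle has a marked side, then a second side has Gromov product at most $r_0+3\delta$. That side lies in the same track, and the third side is far. So every triangle has zero or two marked sides. It follows that the marked edges of a marked simplex $\sigma$ form a complete bipartite graph on all its vertices and lie in a single track $C=C(\sigma)$. The two parts are $\sigma\cap U_{a_C}$ and $\sigma\cap U_{b_C}$.

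For a track $C$, let $\pi$ send $U_{a_C}$ to $a_C\in U_{a_C}$ and $U_{b_C}$ to $b_C\in U_{b_C}$. Order the vertices of $X$. For $v_0<\cdots<v_j$ in $U_{a_C}\sqcup U_{b_C}$, put
\[h_C[v_0,\ldots,v_j]=\sum_i(-1)^i[v_0,\ldots,v_i,\pi v_i,\ldots,\pi v_j],\]
where tuples with a repeated vertex are zero. Then $\partial h_C+h_C\partial=\pi_*-\mathrm{id}$. Define $\beta(\rho)=c(h_{C(\rho)}\rho)$ on marked $(n-1)$-simplices $\rho$, and $\beta=0$ on all other $(n-1)$-simplices.

If $\sigma\in\Sigma$ is not marked, then $\partial^*\beta(\sigma)=0$, and $c(\sigma)=0$ by Lemma~\ref{lem:cocycle}(2). Suppose $\sigma$ is marked, with track $C$. Its marked faces have the same track. An unmarked $(n-1)$-face $\rho$ lies in one of $U_{a_C}$, $U_{b_C}$, and so does $h_C\rho$. Thus $c(h_C\rho)=0$, again by Lemma~\ref{lem:cocycle}(2). Since $c$ is a cocycle,
\[\partial^*\beta(\sigma)=c(h_C\partial\sigma)=c(\pi_*\sigma)-c(\sigma)=-c(\sigma).\]
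The last equality holds because $\pi$ takes two values and $n\geq2$. So the coarse cocycle $c+\partial^*\beta$ vanishes on $\Sigma$. As $\Sigma$ is detecting, this contradicts Lemma~\ref{lem:cocycle}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covol}]
Let $\Sigma$ be an invariant random detecting set in the Cayley graph. Put $F(y,x)=\E\sum_{\tau\ni y}m(\tau,x)$, summing over triangles of $K$. Since $F(gy,gx)=F(y,x)$ for $g\in A$, Proposition~\ref{prop:lower} and \eqref{eq:mass} give
\[3\leq\sum_yF(y,1)=\sum_xF(1,x)\leq M\binom n2\E\deg_\Sigma(1).\]
Hence $0<v(A)<\infty$. By Lemma~\ref{lem:v}, two geometric actions on the same graph that are free on vertices have equal covolume.

For arbitrary geometric actions on a graph $X$, apply Lemma~\ref{lem:free} to both with the same integer. Join two points of the resulting set when their images in $X$ are equal or adjacent. Both actions lift to actions on this graph that are free on vertices, and both covolumes are multiplied by the same number.
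\end{proof}

\section{Action rigidity and Kurosh decompositions}

We now prove the following theorem, and then the converses needed for Theorems~\ref{thm:main} and~\ref{thm:general}.

\begin{thm}\label{thm:comb}
Let $G$ be a finitely presented infinite-ended group whose one-ended factors are virtually torsion-free, lie in $\cC$, and are graph rigid in $\cC$. Suppose that either
\begin{enumerate}
\item[(a)] every one-ended factor is strongly graph rigid in $\cC$, or
\item[(b)] every one-ended factor is residually finite and admissible in $\cC$.
\end{enumerate}
Then $G$ is action rigid in $\cC$.
\end{thm}

\begin{rema}\label{rem:gd}
Let $\cC$ be the class of residually finite groups or of virtually torsion-free groups. Suppose $A,B\in\cC$ act geometrically on a graph $X$, and that $\Aut(X)$ has a compact open normal subgroup $K$. Finite-index subgroups of $A$ and $B$ embed in $\Aut(X)/K$ with finite index. The intersection of the images lifts to isomorphic subgroups of equal covolume. So graphically discrete groups in $\cC$ are strongly graph rigid in $\cC$, and case (a) contains \cite[Theorem C]{MSSW} and \cite[Theorem 1.1]{SW}.
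\end{rema}

\subsection{Commensurability of free products}
For $G=A_1*\cdots*A_k*F_n$ with each $A_i$ one-ended, put $r(G)=k+n-1$. By Kurosh's theorem this depends only on $G$, and it is multiplied by $d$ on passing to a subgroup of index $d$.

\begin{lemma}\label{lem:kurosh}
Let $G$ and $G'$ be infinite-ended free products of this form. Suppose their one-ended factors are assigned types $v$, and that each factor of type $v$ contains a copy of a group $N_v$ with finite index. Denote the indices by $d_i$ in $G$ and $d_j'$ in $G'$, and set
\[\rho_v=\frac1{r(G)}\sum_{i\text{ of type }v}\frac1{d_i},\qquad\rho_v'=\frac1{r(G')}\sum_{j\text{ of type }v}\frac1{d_j'}.\]
If $\rho_v=\rho_v'$ for every $v$, then $G$ and $G'$ are commensurable.
\end{lemma}

\begin{proof}
Write $r=r(G)$, $r'=r(G')$ and $\rho=\sum\rho_v$. Let $d$ be a common multiple of the $d_i$ such that
\begin{equation}\label{eq:rank}
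b=1+dr-\sum_i d/d_i=1+dr(1-\rho)
\end{equation}
is non-negative. We claim that $G$ acts transitively on $d$ points so that every $A_i$-orbit is a copy of $A_i/N_v$, where $v$ is the type of $A_i$.

If $n\geq1$, let a free generator act as a $d$-cycle. If $n=0$, choose for each $i$ a partition of the points into parts of size $d_i$, so that the incidence graph of points and parts has as few components as possible. This graph has Euler characteristic $1-b\leq1$. If it is disconnected, it therefore has an edge on a cycle, joining a point $x$ to a part of the $i$-th partition, say. Exchanging $x$, in the $i$-th partition only, with a point of another component merges the two components. So the graph is connected, which proves the claim.

A point stabilizer of this action is isomorphic to
\[\bigl(\mathop{\ast}_v N_v^{*dr\rho_v}\bigr)*F_b.\]
It remains to choose $d$, and $d'$ for $G'$, with $dr=d'r'$. If $\rho\leq1$, any sufficiently divisible common value will do. If $\rho>1$, then $n+\sum_i(1-1/d_i)<1$, so $n=0$ and at most one $d_i$ exceeds $1$. Taking $d=\max d_i$ gives $b=0$, that is, $dr=1/(\rho-1)$. The same applies to $G'$.
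\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comb}]
Let $G$ and $G'\in\cC$ act geometrically on $X$. Let $L=\Isom(X)$, and let $T$ be the tree of Theorem~\ref{thm:tree}. Write $VT=V_0\sqcup V_1$ according to whether the stabilizer in $L$ is compact or one-ended. Our types will be representatives $v$ of the $L$-orbits in $V_1$.

For each type $v$, let $K_v$ be the stabilizer of an edge at $v$. The group $L_v$ acts on a connected, locally finite, one-ended graph $X_v$ with vertex set $L_v/K_v$, namely a Cayley--Abels graph \cite{KM}. For $w\in Lv$, an element of $L$ taking $v$ to $w$ identifies $VX_v$ with the fiber of $L/K_v\to Lv$ over $w$. This gives geometric actions of $G_w$ and $G'_w$ on $X_v$, and
\begin{equation}\label{eq:sum}
\sum_{w\in G\backslash Lv}\covol(G_w,X_v)=\covol(G,L/K_v).
\end{equation}
The same formula holds for $G'$. The groups $G_w$ and $G'_w$, for $w\in V_1$, are the one-ended factors of $G$ and $G'$, and they lie in $\cC$.

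Since $G_v$ is graph rigid, all the groups $G_w,G'_w$ with $w\in Lv$ are commensurable. Call $v$ \emph{balanced} if $G_v$ is strongly graph rigid in $\cC$. Then any two of these groups have isomorphic finite-index subgroups of equal covolume on $X_v$. These conclusions persist in finite-index subgroups, because isomorphisms preserve index. By Lemma~\ref{lem:vtf} we may therefore assume that $G$ and $G'$ are torsion-free. Each is now a free product of one-ended factors and a free group. In case (b) we may also assume that both free groups are non-trivial. Indeed, by \eqref{eq:rank} this holds for the kernel of a map onto a product of non-trivial finite quotients of the factors.

Let $\lambda$ be the ratio in Lemma~\ref{lem:ratio}. Both groups act freely on $V_0$ and on the set $ET$ of edges, so
\begin{equation}\label{eq:r}
r(G')=|G'\backslash ET|-|G'\backslash V_0|=\lambda\bigl(|G\backslash ET|-|G\backslash V_0|\bigr)=\lambda r(G).
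\end{equation}
By intersecting finitely many subgroups, choose a group $N_v$ that embeds with finite index in each factor of type $v$ of $G$ and $G'$. If $v$ is balanced, choose the embeddings so that their images all have the same covolume $c_v$ on $X_v$. Then \eqref{eq:sum} and \eqref{eq:r} give
\[\rho_v=\frac{\covol(G,L/K_v)}{c_v\,r(G)}=\frac{\covol(G',L/K_v)}{c_v\,r(G')}=\rho_v'.\]
In case (a), Lemma~\ref{lem:kurosh} completes the proof.

In case (b), suppose $\rho_v\neq\rho'_v$, say $\rho_v<\rho_v'$. The ratios $[N_v:M]/[N_v:M']$, for isomorphic finite-index subgroups $M,M'$, form a subgroup of $\Q_{>0}$ that depends only on the commensurability class of $N_v$. It is non-trivial by admissibility, since $v$ is not balanced. Choose $M,M'$ with ratio $\mu\geq\rho_v'/\rho_v$, and choose a rational $\theta\in[0,1]$ with $1-\theta+\theta\mu=\rho_v'/\rho_v$. Do this for every such $v$, with the roles of $G$ and $G'$ exchanged when $\rho_v>\rho'_v$. Let $l$ be a common denominator of the numbers $\theta$.

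Replace $G$ and $G'$ by the kernels of surjections to $\Z/l$ that kill the one-ended factors. Each factor is replaced by $l$ copies of itself, and the numbers $\rho_v,\rho'_v$ are unchanged. Now use $M$ in place of $N_v$, except that in $\theta l$ of the copies of each factor of type $v$ in $G$ we use $M'$. This makes $\rho_v=\rho_v'$. After treating every type in this way, Lemma~\ref{lem:kurosh} applies.
\end{proof}

\subsection{Necessity}

\begin{prop}\label{prop:converse}
Let one-ended groups $A$ and $B$ act geometrically on a graph $X$. There is $a\geq1$ with the following property. Let $C$ be a non-trivial free product of finitely many one-ended groups and a finitely generated free group. Then $G=A*C*F_{a-1}$ has a common model geometry with
\[G'=B^{*p}*C^{*q}*F_{qa-p-q+1}\]
for some $p,q\geq1$. Moreover, if $A$ is finite index rigid and $G$ is commensurable to $G'$, then $A$ and $B$ have isomorphic finite-index subgroups of equal covolume on $X$.
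\end{prop}

\begin{proof}
By Lemma~\ref{lem:free}, lift both actions to free actions on $\Omega=VX\times\{1,\ldots,t\}$, with $a$ and $b$ orbits respectively. Color $\Omega$ by the $\Aut(X)$-orbits in $VX$. If $A$ and $B$ have $a_j$ and $b_j$ orbits of color $j$, then $ab_j=ba_j$ by Lemma~\ref{lem:ratio}. Let $X'$ be a Cayley graph of $C$. Color $\Omega'=VX'\times\{1,\ldots,a\}$ by the second coordinate, using color $j$ exactly $a_j$ times.

Consider a tree-like arrangement of copies of $X$ and $X'$ in which the points of the copies of $\Omega$ are matched bijectively with the points of the copies of $\Omega'$, preserving colors. Each matched pair contributes an edge between the underlying vertices. The color-preserving automorphisms of $(X,\Omega)$ and of $(X',\Omega')$ are transitive on each color. So any two such arrangements are isomorphic, by extending an isomorphism one copy at a time. Call this graph $Z$.

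Match $a$ copies of $B\backslash\Omega$ with $b$ copies of $C\backslash\Omega'$, preserving colors, and take a connected component of the resulting bipartite graph. This gives a graph of groups with $p$ vertex groups $B$, with $q$ vertex groups $C$, and with $pb=qa$ trivial edge groups. Its fundamental group is $G'$. Blowing up the vertices of its Bass--Serre tree to copies of $X$ and $X'$ gives a geometric action of $G'$ on $Z$. Matching $A\backslash\Omega$ with $C\backslash\Omega'$ gives a geometric action of $G$ on $Z$.

Suppose $A$ is finite index rigid. For a one-ended group $P$, let $\nu(P)=[A:M]/[P:M]$ if some group $M$ has finite index in both $A$ and $P$, and let $\nu(P)=0$ otherwise. This is well defined. Extend $\nu$ to free products by summing over the one-ended free factors. By Kurosh's theorem $\nu$ is multiplicative in the index, so $\nu/r$ is a commensurability invariant; compare \cite{LS}. We have
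\[r(G')=q\,r(G),\qquad\nu(G)=1+\nu(C),\qquad\nu(G')=p\,\nu(B)+q\,\nu(C).\]
If $G$ and $G'$ are commensurable, then $\nu(B)=q/p=\covol(B,X)/\covol(A,X)$. This is the required conclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:covol}, a one-ended hyperbolic group that is graph rigid in $\cC$ is strongly so. Hence (1) implies (2) by Theorem~\ref{thm:comb}(a), and clearly (2) implies (3).

Assume (3), and let $B\in\cC$ act geometrically on the same graph as $A=H_1$. Take $a$ from Proposition~\ref{prop:converse}, take $n\geq a$ as in (3), and put $C=H_2*\cdots*H_k*F_{n-a+1}$. The class $\cC$ is closed under finite free products, so $G'$ lies in $\cC$ and is commensurable to $G$. Since $H_1$ is finite index rigid, $B$ is commensurable to $H_1$. The same argument applies to each $H_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Sufficiency and the final statement are Theorem~\ref{thm:comb}(b). For necessity, let $B\in\cC$ act geometrically on the same graph as $A$, and apply Proposition~\ref{prop:converse} with $C=\Z$. Then $G'$ is commensurable to $G=A*F_a$, so their one-ended factors $B$ and $A$ are commensurable. If $A$ is finite index rigid, the proposition also gives equality of covolumes.
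\end{proof}

\section{Incommensurable lattices in a hyperbolic cube complex}

This section contains the proofs of Theorem~\ref{thm:example} and Corollary~\ref{cor:example}. It does not depend on Sections~3 and~4.

\subsection{A Rips construction}
The Baumslag--Solitar group $BS(2,3)$ is torsion-free and not residually finite \cite{BaS}. So it contains an element $w\neq1$ that lies in every finite-index subgroup. Take two copies $(P_1,w_1)$ and $(P_2,w_2)$, let $z$ have order two, and form the finitely presented amalgam
\[Q=(P_1\times\langle z\rangle)*_{\Z\times\Z/2}(P_2\times\langle z\rangle),\]
identifying $z$ with $z$ and $w_1$ with $w_2z$. The element $z$ is central of order two. It lies in every finite-index subgroup of $Q$, because $w_1$ and $w_2$ do. The quotient $Q/\langle z\rangle=P_1*_\Z P_2$ is torsion-free. A surjection $P_1\to\Z$ must kill $w_1$, so it extends to a surjection $Q\to\Z$ that kills $P_2$ and $z$.

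The Rips construction \cite{Rips} gives an exact sequence
\[1\to N\to A\to Q\to1\]
with $N$ finitely generated and $A$ a torsion-free, finitely presented $C'(1/6)$ group. So $A$ is hyperbolic, and by \cite{Wise} it is the fundamental group of a compact non-positively curved cube complex $Y$. Let $S$ be the preimage of $\langle z\rangle$. It is a finitely generated normal subgroup of $A$ that contains $N$ with index two.

\begin{lemma}\label{lem:elliptic}
If a finite-index subgroup $A_0\leq A$ acts on a tree without inversions and with trivial or cyclic edge stabilizers, then it fixes a vertex. In particular, $A$ is one-ended.
\end{lemma}

\begin{proof}
Otherwise, pass to the minimal subtree. The group $N_0=N\cap A_0$ is finitely generated. It is a non-trivial normal subgroup of a torsion-free non-elementary hyperbolic group, so it is not cyclic. If $N_0$ fixed a vertex, it would fix the whole tree by normality, which is impossible. So $N_0$ has a unique minimal subtree, on which it acts cocompactly, and by normality this is the whole tree. An edge stabilizer then has image of finite index in $A_0/N_0$. But $Q$ is not virtually cyclic. The last statement follows from Stallings' theorem.
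\end{proof}

\subsection{The complexes}
Remove an open square from a $3\times3$ square torus and double the result along its boundary $\gamma$. This gives a non-positively curved square complex $F$, homeomorphic to a closed surface of genus two. The curve $\gamma$ is a simple closed geodesic of length four.

Let $Y'$ be a non-positively curved cube complex. Let $W$ be an oriented graph, possibly disconnected, with a map $\theta:W\to Y'$ that sends edges to edges. Form $Z(Y',W)$ from $Y'\times\{0,1\}$ by adding, for each vertex $u$ of $W$, an edge from $(\theta u,0)$ to $(\theta u,1)$. We call these edges \emph{rungs}. For each edge $e$ of $W$, the boundary of $e\times[0,1]$ defines a closed path $\gamma_e$ of length four in $Z(Y',W)$. It is a local geodesic, because rungs give isolated vertices in links. Form $X(Y',W)$ by adding, for each $e$, a copy of $F$ and a cylinder joining its curve $\gamma$ to $\gamma_e$. The attaching maps are local isometries. So $X(Y',W)$ is a non-positively curved cube complex, in which $Z(Y',W)$ is locally convex \cite[II.11]{BH}.

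Choose finitely many non-trivial generators of $S$, and represent them by closed edge paths at a base vertex $y\in Y$. This defines a map $\Theta\to Y$ from a wedge of subdivided circles. Let $\Theta'\to\Theta$ be the connected double cover determined by $\pi_1(\Theta)\to S\to S/N$. The images of $\pi_1(\Theta)$ and $\pi_1(\Theta')$ in $A$ are $S$ and $N$.

For $m\geq1$, let $A_m$ be the kernel of $A\to Q\to\Z\to\Z/m$, and let $Y_m\to Y$ be the corresponding cover. Since $S\leq A_m$, the pullback of $\Theta$ to $Y_m$ consists of $m$ copies of $\Theta$. Let $W_m$ be the double cover of this pullback that is $\Theta'$ over one copy and is trivial over the others. Define
\[X_m=X(Y_m,W_m),\qquad\Gamma_m=\pi_1(X_m).\]
Let $\wt\Theta$ and $\wt W_m$ be the pullbacks of $\Theta$ and $W_m$ to the universal cover $\wt Y$. As an $A_m$-set,
\begin{equation}\label{eq:components}
\pi_0(\wt W_m)\cong A_m/N\ \sqcup\ \bigsqcup_{i=1}^{2m-2}A_m/S.
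\end{equation}

\begin{lemma}\label{lem:common}
The complexes $X_m$ have a common cover, and the groups $\Gamma_m$ are hyperbolic.
\end{lemma}

\begin{proof}
A loop in $\wt\Theta$ projects to a loop in $\Theta$ that is trivial in $A$, and such a loop lifts to $\Theta'$. Hence the double cover $\wt W_m\to\wt\Theta$ is trivial, and
\[X(\wt Y,\wt W_m)\cong X(\wt Y,\wt\Theta\sqcup\wt\Theta).\]
The complex on the left covers $X_m$, with deck group $A_m$. The complex on the right does not depend on $m$.

The group $\pi_1Z(Y_m,W_m)$ is a free product of two copies of $A_m$ and a free group, so it is torsion-free and hyperbolic. We obtain $\Gamma_m$ from it by finitely many amalgamations with $\pi_1(F)$ over the maximal cyclic subgroup $\langle\gamma\rangle\leq\pi_1(F)$. An amalgam of torsion-free hyperbolic groups over an infinite cyclic subgroup that is maximal cyclic in one of them is hyperbolic \cite{BF,KhM}.
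\end{proof}

\subsection{Coarse separation by a block}
Fix $m$ and let $\wt X$ be the universal cover of $X_m$. Call the components of the preimages of $Z(Y_m,W_m)$, of the copies of $F$, and of the cylinders \emph{sheets}, \emph{planes} and \emph{strips}. Thus $\wt X$ is a tree of sheets and planes joined by strips. Each strip meets its sheet in a \emph{line}, which covers some $\gamma_e$. Each sheet is in turn a tree of copies of $\wt Y$, called \emph{blocks}, joined by rungs. A line projects to a bi-infinite geodesic in this tree of blocks. A \emph{branch} is either component of a sheet with one open rung removed. Blocks and planes are one-ended.

For a block $B$, let $W_B$ be the graph with a vertex for each rung at $B$ and an edge for each line through $B$. The edge joins the rungs by which the line enters and leaves $B$. Identifying $B$ with $\wt Y$ and its stabilizer with $A_m$ identifies $W_B$ equivariantly with $\wt W_m$. The circles of $\Theta$ have infinite order in $A$, so every vertex of $W_B$ lies on an embedded bi-infinite path. Consequently,
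\begin{equation}\label{eq:infinite}
\text{after any one vertex is deleted from $W_B$, all components are infinite.}
\end{equation}

The stabilizer of $B$ meets trivially the stabilizer of every other block, of every plane, of every strip, and of every sheet not containing $B$. Indeed, rungs have trivial stabilizers, and a non-trivial element preserving a strip translates its line and so preserves no block of the adjacent sheet. All these subspaces have cocompact stabilizers. Hence each of them meets $N_r(B)$ in a compact set, for every $r$. Since sheets are convex, the same is true of a branch on the far side of a rung at $B$.

Let $D\subset\wt X$ be a closed set that meets every plane and every strip in a compact set. If $E$ is a plane, or a block that meets $D$ in a compact set, let $\varepsilon(E)$ be the component of $\wt X-D$ containing the end of $E$. If a line is joined by its strip to the plane $P$, then both of its ends lie in $\varepsilon(P)$.

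\begin{lemma}\label{lem:branch}
If a branch meets $D$ in a compact set, then $\varepsilon$ takes a single value on its blocks, and this component contains every end of a line that lies in the branch. If a sheet meets $D$ in a compact set, then $\varepsilon$ takes a single value on its blocks and the adjacent planes.
\end{lemma}

\begin{proof}
Root the branch at the block $E$ next to the removed rung. We induct on the least $j\geq0$ such that the branch meets $D$ only in blocks of depth less than $j$ and the open rungs at those blocks. If $j=0$, the branch is a connected set disjoint from $D$, and the claim is clear.

Otherwise, by induction each of the sub-branches hanging from $E$ determines a single component of $\wt X-D$. If the rungs of two sub-branches are adjacent in $W_E$, then some line has one end in each, so they determine the same component. By compactness, all but finitely many sub-branches determine $\varepsilon(E)$. By \eqref{eq:infinite}, they all do. An end of a line in the branch lies in some sub-branch, so the induction is complete.

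The second statement follows, since any two blocks of a sheet lie in a common branch and every line has an end in some branch.
\end{proof}

For blocks $E,E'\neq B$, write $E\sim_BE'$ if, for every $r$, the ends of $E$ and $E'$ lie in the same component of $\wt X-N_r(B)$.

\begin{prop}\label{prop:separation}
The group $\Gamma_m$ is one-ended. For each block $B$, the set of $\sim_B$-classes is in bijection with $\pi_0(W_B)$, equivariantly under the stabilizer of $B$.
\end{prop}

\begin{proof}
For compact $D$, Lemma~\ref{lem:branch} shows that $\varepsilon$ is constant on all blocks and planes. So all blocks determine the same end of $\wt X$, and $\Gamma_m$ fixes this end. A non-elementary hyperbolic group with more than one end fixes no end, since it acts minimally on its boundary. Thus $\Gamma_m$ is one-ended.

Let $Z_0$ be the sheet containing $B$. Then $Z_0-B$ has one component for each vertex of $W_B$, consisting of an open rung and a branch. The rest of $\wt X$ consists of one connected set for each line $\ell$ in $Z_0$, attached along $\ell$; we say that this set lies \emph{beyond} $\ell$. If $\ell$ misses $B$, it lies in one of these branches. Otherwise $\ell$ is an edge of $W_B$, and it meets exactly the two branches at the endpoints of that edge. Hence the components of $\wt X-B$ correspond equivariantly to the components of $W_B$. Each of them contains a block, and blocks in different components are not equivalent.

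Conversely, take $D=N_r(B)$. By Lemma~\ref{lem:branch}, $\varepsilon$ is constant on the blocks of each branch hanging from $B$. By the same lemma it is constant on the blocks and planes beyond each line $\ell\subset Z_0$. The latter value agrees with the value on each of those branches that contains an end of $\ell$. So $\varepsilon$ is constant on the blocks in each component of $\wt X-B$.
\end{proof}

\subsection{A commensurability invariant}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $\varphi:\Lambda\to\Lambda'$ be an isomorphism between finite-index subgroups of $\Gamma_m$ and $\Gamma_{m'}$. By Lemma~\ref{lem:common} and Proposition~\ref{prop:separation}, it only remains to show that $m=m'$.

The stabilizer $\Lambda_B$ of a block is isomorphic to a finite-index subgroup of $A$. By Lemma~\ref{lem:elliptic}, $\varphi(\Lambda_B)$ preserves a sheet or a plane. It cannot preserve a plane: $\pi_1(F)$ splits over $\langle\gamma\rangle$ with free vertex groups, so Lemma~\ref{lem:elliptic} would make the one-ended group $\Lambda_B$ free. So it preserves a sheet and, by the same lemma, a block $\varphi B$ of that sheet. This block is unique, since stabilizers of distinct blocks meet trivially. Applying the argument to $\varphi^{-1}$ shows that $B\mapsto\varphi B$ is a $\varphi$-equivariant bijection on blocks, and that $\varphi(\Lambda_B)=\Lambda'_{\varphi B}$.

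The quasi-isometry of universal covers induced by $\varphi$ sends each block $E$ to within finite Hausdorff distance of $\varphi E$. It therefore carries the relation $\sim_B$ to $\sim_{\varphi B}$. By Proposition~\ref{prop:separation}, the $\Lambda_B$-set $\pi_0(W_B)$ is isomorphic, via $\varphi$, to the $\Lambda'_{\varphi B}$-set $\pi_0(W_{\varphi B})$.

We recover $m$ from this action using \eqref{eq:components}. Let $J$ be the image of $\Lambda_B$ in $A_m/N\leq Q$, and let $j$ be its index in $A_m/N$. Since $J$ has finite index in $Q$, it contains $z$. So $A_m/N$ splits into $j$ orbits, and on each of them the induced permutation group is $J$, which has torsion. Each copy of $A_m/S$ also splits into $j$ orbits, and on each of them the induced permutation group is $J/\langle z\rangle$, which is torsion-free. The number of orbits of the second kind, divided by the number of the first kind, is $2m-2$. Hence $m=m'$.
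\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:example}]
For (1), take the barycentric subdivision of $\wt X$. For (3), take special finite covers of $X_1$ and $X_2$.

For (2), wedge a finite presentation complex for $H'$ onto $X_m$ at each of the $m$ vertices of $Y_m\times\{0\}$ above $y$. The resulting complexes have a common cover, obtained from the cover in Lemma~\ref{lem:common} by wedging on a copy at each vertex of $\wt Y\times\{0\}$ above $y$. So the residually finite hyperbolic groups $\Gamma_m*(H')^{*m}$ all act geometrically on one graph. The $\Gamma_m$ are pairwise incommensurable one-ended factors of these groups. Each commensurability class therefore contains only finitely many of them.
\end{proof}

\end{document}
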